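\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}\newcommand{\fp}{\mathfrak p}\newcommand{\fl}{\mathfrak l}
\newcommand{\PSL}{\mathrm{PSL}}\newcommand{\PGL}{\mathrm{PGL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aut}{\mathrm{Aut}}\newcommand{\End}{\mathrm{End}}\newcommand{\Ad}{\mathrm{Ad}}
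\newcommand{\Comm}{\mathrm{Comm}}\newcommand{\Fil}{\mathrm{Fil}}\newcommand{\Nm}{\mathrm N}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}\newcommand{\ph}{\varphi}

\begin{document}

\title[Hidden symmetries of Shimura curves]{Hidden symmetries and \'etale correspondences of modular and Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If a congruence subgroup $\Gamma$ of $\PSL_2(\R)$ has elliptic or parabolic elements, the compact Riemann surface $X_\Gamma$ is uniformized by a surface group different from $\Gamma$. We prove that, with finitely many exceptions for each degree of the totally real base field, this surface group is not arithmetic and its commensurator comes from a congruence group containing $\Gamma$. Under the same restriction, every finite \'etale correspondence between two curves $X_{\Gamma_1}$ and $X_{\Gamma_2}$, of any degree, is a Hecke correspondence. Correspondences of degree one give the conjecture of Kontogeorgis and Rotger on exceptional automorphisms over fields of bounded degree. The proofs use a uniqueness theorem for liftings of Frobenius with poles at the supersingular points.
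\end{abstract}

\maketitle

\section{The commensurator of a Shimura curve}

\subsection{Congruence groups and \'etale correspondences}

Let $F$ be a totally real field and $B/F$ a quaternion algebra which is split at exactly one real place. For an order $\cO$ of $B$, the group $\cO^1$ of elements of reduced norm $1$ maps onto a lattice $P\cO^1$ of $\PSL_2(\R)$. A {\em congruence group} is a discrete subgroup $\Gamma\subset\PSL_2(\R)$ which contains the image of $\{\gamma\in\cO^1:\gamma\equiv1\bmod N\cO\}$ for some $B$, $\cO$ and $N\ge1$. We call $[F:\Q]$ the {\em degree} of $\Gamma$.

For a lattice $\Gamma$, let $X_\Gamma$ be the compactified quotient of the upper half plane $\cH$, and let $g$ be its genus. For $x\in X_\Gamma$ let $m_\Gamma(x)$ be the order of the corresponding stabilizer, with $m_\Gamma(x)=\infty$ at the cusps. Put
\begin{equation}\label{chi}
\chi(\Gamma)=2g-2+\sum_x\Big(1-\frac1{m_\Gamma(x)}\Big),\qquad \eps(\Gamma)=1-\frac{2g-2}{\chi(\Gamma)}.
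\end{equation}
The area of $\Gamma\backslash\cH$ is $2\pi\chi(\Gamma)$, and $\chi(\Gamma)\ge1/42$. By Borel \cite{Bo}, arithmetic lattices with bounded $\chi$ fall into finitely many conjugacy classes. Groups will always be counted up to conjugacy.

Let $B_\Gamma\subseteq\Aut(X_\Gamma)$ be the group induced by the normalizer of $\Gamma$.

\begin{conjecture}[Kontogeorgis--Rotger \cite{KR}]\label{conj}
Only finitely many congruence groups satisfy $\Aut(X_\Gamma)\ne B_\Gamma$.
\end{conjecture}

There is a wider question behind this conjecture. If $g\ge2$, then $X_\Gamma=\Delta_\Gamma\backslash\cH$ for a torsion-free cocompact lattice $\Delta_\Gamma$, which we call the {\em surface group} of $X_\Gamma$. When $\eps(\Gamma)=0$ we may take $\Delta_\Gamma=\Gamma$. Otherwise $\Delta_\Gamma$ is given only by the uniformization theorem. Automorphisms of $X_\Gamma$ come from the normalizer of $\Delta_\Gamma$. The remaining elements of the commensurator $\Comm(\Delta_\Gamma)$ give the {\em hidden symmetries} of the curve, which are isomorphisms between its finite \'etale covers. By Margulis \cite{Ma}, $\Comm(\Delta_\Gamma)$ is dense if $\Delta_\Gamma$ is arithmetic and is a lattice if not. One would like to know which case occurs, what the commensurator is, and when two curves $X_\Gamma$ have a common \'etale cover.

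\begin{definition}
An {\em \'etale correspondence} between $X_{\Gamma_1}$ and $X_{\Gamma_2}$ is a connected curve $Z$ with finite \'etale maps $\pi_i:Z\to X_{\Gamma_i}$. It is {\em modular} if $m_{\Gamma_1}\circ\pi_1=m_{\Gamma_2}\circ\pi_2$.
\end{definition}

If $Z$ is modular, the common function makes it an orbifold covering of both $\Gamma_i\backslash\cH$. Hence $Z=X_{\Gamma_3}$ for a subgroup $\Gamma_3$ of finite index in $\Gamma_1\cap\alpha^{-1}\Gamma_2\alpha$, with $\alpha\in\PSL_2(\R)$, and the two maps are induced by $\tau\mapsto\tau$ and $\tau\mapsto\alpha\tau$. In other words, $Z$ is a Hecke correspondence. In particular, the graph of an automorphism is modular exactly when the automorphism lies in $B_\Gamma$.

Apart from the case of triangle groups, the earlier work known to us concerns correspondences of degree one. Write $X_0(D,N)$ for the curve over $\Q$ of discriminant $D\ge1$ and Eichler level $N$, and $W_0(D,N)$ for its Atkin--Lehner group.

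\begin{theorem}\label{known}
For curves of genus at least $2$, the following statements are known.
\begin{enumerate}
\item[(i)] (Kenku--Momose \cite{KM}, Elkies \cite{El1}, Harrison \cite{Ha}) The automorphisms of $X_0(N)$ are modular for $N\ne37,63,108$.
\item[(ii)] (Kontogeorgis--Rotger \cite{KR}) If $D>1$ and $N$ is square-free, $W_0(D,N)$ has index at most $2$ in $\Aut(X_0(D,N))$.
\item[(iii)] (Dose--Lido--Mercuri \cite{DLM1,DLM2}) The automorphisms of Cartan modular curves of large level are modular. So are those of the geometrically connected modular curves $X_H$ of prime level greater than $311$.
\item[(iv)] (Ad\v zaga--P\u adurariu--Saia \cite{APS}) Only finitely many pairs of distinct Atkin--Lehner quotients of the curves $X_0(D,N)$ with $N$ square-free are isomorphic.
\item[(v)] (Takeuchi \cite{Ta}) Only finitely many triangle groups are arithmetic. Hence the surface group of $X(N)$, which lies in the triangle group $(2,3,N)$, is arithmetic for only finitely many $N$.
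\end{enumerate}
\end{theorem}

The index in $(ii)$ is shown to be $1$ for many more curves in \cite{MPSS}. For modular curves of arbitrary level, Conjecture \ref{conj} is posed again in \cite{DLM2}.

\subsection{Main results}

Fix an integer $d\ge1$.

\begin{theorem}\label{A}
Consider the congruence groups $\Gamma$ of degree at most $d$ which contain an elliptic or a parabolic element. For all but finitely many of them, $g\ge2$ and:
\begin{enumerate}
\item[(i)] The surface group $\Delta_\Gamma$ is not arithmetic.
\item[(ii)] The map $X_\Gamma\to\Comm(\Delta_\Gamma)\backslash\cH$ is the natural projection $X_\Gamma\to X_{\Gamma^+}$ for a congruence group $\Gamma^+\supseteq\Gamma$.
\end{enumerate}
\end{theorem}

Part $(i)$ excludes all arithmetic groups, congruence or not, over fields of any degree.

\begin{theorem}\label{B}
There is a finite set of congruence groups with the following property. If $\Gamma_1$ and $\Gamma_2$ are congruence groups of degree at most $d$ outside this set, then every \'etale correspondence between $X_{\Gamma_1}$ and $X_{\Gamma_2}$ is modular.
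\end{theorem}

The degree of the correspondence is not restricted, and the two groups are not assumed to come from the same field or algebra. Correspondences of degree one give at once the following statement.

\begin{corollary}\label{aut}
For $\Gamma_1,\Gamma_2$ as in Theorem \ref{B}, every isomorphism $X_{\Gamma_1}\to X_{\Gamma_2}$ is induced by an element of $\PSL_2(\R)$ conjugating $\Gamma_1$ to $\Gamma_2$. In particular, Conjecture \ref{conj} holds for groups of bounded degree, and so for all modular curves and all Shimura curves over $\Q$.
\end{corollary}

For the curves studied in \cite{KR} the commensurator can be named.

\begin{corollary}\label{X0}
Let $N$ be square-free and $DN$ sufficiently large. Let $X=X_0(D,N)/U$ with $U\subseteq W_0(D,N)$, and assume that $X$ has a cusp or an elliptic point. Then $X$ has no hidden symmetries: its surface group $\Delta$ is normal in $\Comm(\Delta)$, with quotient $W_0(D,N)/U$. Two such curves with different pairs $(D,N)$ have no common finite \'etale cover.
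\end{corollary}

\begin{remark}
We do not obtain finiteness when the degree is unbounded, so that case of Conjecture \ref{conj} is not settled here. The argument needs a good prime of $F$ of norm less than $1/\eps(\Gamma)$, and the bound on the degree is used to find one.
\end{remark}

\subsection{Overview of the article}

Section \ref{S2} shows that $\Gamma$ has few bad primes and that $\eps(\Gamma)$ is at most a negative power of the area. Estimates of this kind occur in work on Benjamini--Schramm convergence (cf.\,\cite{ABB,FR}). We prove the version we need, using arguments on strong approximation which go back to Serre \cite{Se} and Nori \cite{No}.

Section \ref{S3} contains the main tool, Theorem \ref{rig}: a curve over the Witt vectors has at most one orbifold structure which has small $\eps$ and admits a canonical lifting of Frobenius. Such liftings, their differentials and their Schwarzian equations come from the work of Dwork and Deligne (cf.\,\cite{Ka}) and of Ihara \cite{Ih1,Ih2}; see also Mochizuki \cite{Mo}. The use of a negative power of the canonical bundle to prove uniqueness of a lifting is Ihara's idea. Here we apply it to liftings attached to two different orbifold structures.

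In Section \ref{S4} we construct the lifting on $X_\Gamma$. We then show that a Fuchsian group containing $\Delta_\Gamma$ with index prime to $p$ acts on an \'etale cover of $X_\Gamma$ with good reduction at $p$. Theorems \ref{A} and \ref{B} are deduced in subsections \ref{pA} and \ref{pB}. Subsection \ref{ex} contains the proof of Corollary \ref{X0} and some examples.

\section{Good primes, cusps and elliptic points}\label{S2}

Let $\Gamma$ be a congruence group of degree at most $d$. Throughout this section, $c$, $C$ and all implied constants are positive and depend only on $d$; they may change from line to line. An elliptic element of order $m$ forces $\cos(2\pi/m)\in F$. Thus $m\le m_0$ for a constant $m_0=m_0(d)\ge3$.

For an Eichler order $\cO$ of square-free level, let $\Gamma_\cO\subset\PSL_2(\R)$ be the image of the elements of $B^\times$ which have totally positive norm and normalize $\cO$. Every arithmetic lattice lies in such a group \cite{Bo}. Choose $\cO$ with $\Gamma\subseteq\Gamma_\cO$. Let $\delta$ be the product of the discriminant of $F$ and the norm of the reduced discriminant of $\cO$. Borel's volume formulas give (cf.\,\cite[\S3]{BGLS})
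\begin{equation}\label{borel}
\delta\ll\chi(\Gamma_\cO)^C,\qquad \chi(P\cO^1)\ll\delta^C.
\end{equation}

A prime $p$ is {\em good} for $\Gamma$ if $p>2m_0+1$, $p\nmid\delta$, and $\Gamma$ contains the image of a principal congruence subgroup of $\cO^1$ of level prime to $p$.

\begin{proposition}\label{est}
\begin{enumerate}
\item[(i)] All but $O(\log(2+\chi(\Gamma)))$ primes are good for $\Gamma$.
\item[(ii)] $\eps(\Gamma)\ll\chi(\Gamma)^{-c}$.
\end{enumerate}
\end{proposition}

Put $G_p=(\cO\otimes\Z_p)^1$ and $G=\prod_pG_p$, and let $G_p(p^k)$ be the kernel of reduction modulo $p^k$. For a closed subgroup $L\subseteq G$, write $L_p$ for its projection to $G_p$.

\begin{lemma}\label{gour}
If $p\ge7$, $p\nmid\delta$ and $L_p=G_p$, then $L\supseteq G_p$.
\end{lemma}

{\bf Proof.} By Goursat's lemma, $G_p/(L\cap G_p)$ is a quotient of a closed subgroup of $\prod_{\ell\ne p}G_\ell$. If it is non-trivial, it has a simple quotient $\PSL_2(\F_{p^i})$. This group is then a subquotient of some $G_\ell$ with $\ell\neq p$, hence of some $\PSL_2(\F_{\ell^j})$. Dickson's list of subgroups excludes this. $\Box$

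\begin{lemma}\label{index}
Let $a,b\in\cO^1$ move a point of $\cH$ by at most $\log M$, where $M\ge2$. Assume that $a$ and $w=[a^{60},b^{60}]$ are hyperbolic. Then $\delta\le M^C$, and the closure $L$ of $\Theta=\langle a,b\rangle$ has index at most $M^C$ in $G$.
\end{lemma}

{\bf Proof.} The trace of a word of bounded length in $a,b$ is an integer of $F$. Its absolute value is at most $M^C$ at the split real place and at most $2$ at the others. In particular $\tau=(\tr a)^2$, which exceeds $4$ at only one place, generates $F$. Also $\cO$ contains the order $\cO_F[a,b]$, whose reduced discriminant is $\tr[a,b]-2\ne0$. Hence $\delta\le M^C$.

Let $\cL$ be the lattice of elements of trace zero in $\cO$. As $w$ is hyperbolic, $\Theta$ lies neither in a Borel subgroup nor in the normalizer of a torus. So $\Ad(\Theta)$ spans $\End_F(\cL\otimes\Q)$ over $F$. Now $\Ad(a)+\Ad(a)^{-1}-2=(\tau-4)\Pi$ for a non-zero idempotent $\Pi$. The $\Q$-span of $\Ad(\Theta)$ therefore contains $F\Pi$, and is the whole of $\End_F(\cL\otimes\Q)$. Choose a $\Q$-basis consisting of words of bounded length. Its Gram determinant for the trace form is an integer $M_1$ with $0<|M_1|\le M^C$, and
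\begin{equation}\label{span}
M_1\End_{\cO_F}(\cL)\subseteq\Z[\Ad(\Theta)].
\end{equation}
Let $p_0$ be a large constant, and $k_0\ll1$ a common exponent of the groups $(\cO/p^2\cO)^\times$ for $p\le p_0$. Put
$$M_2=p_0!\,\delta\,\big|M_1\,\Nm_{F/\Q}\big((\tr w-2)(\tr a^{k_0}-2)\big)\big|\le M^C.$$

Fix $p$. Call $u\in L_p$ {\em admissible} if $u\equiv1\bmod p^2$ when $p\le p_0$, and if $u-1$ is topologically nilpotent when $p>p_0$. In the second case $(u-1)^2\in\fp\cO_\fp$ for all $\fp\mid p$. In both cases $y=\log u$ lies in $\cL\otimes\Z_p$, and $u^t=\exp(ty)$ is a power series in $t$ with integral coefficients tending to $0$. Modulo $\fp$ we have $y\equiv u-1$ and $u^t\equiv1+ty$. Moreover, the reduced norm of $y$ has the same valuation at $\fp$ as $\tr u-2$.

We claim that for each $\fp\mid p$ some admissible $u$ has $\log u\notin\fp M_2\cL_\fp$. If $p\le p_0$, take $u=a^{k_0}$. If $p>p_0$, every element of $L_p$ has an admissible power with exponent prime to $p$. When $w-1$ is topologically nilpotent at $\fp$, take such a power of $w$. Otherwise $\cO_\fp$ is a matrix algebra and $w\not\equiv1\bmod\fp$. The image of $\Theta$ in $\PSL_2(\F_\fp)$ is then not cyclic, dihedral, $A_4$, $S_4$ or $A_5$, so its order is divisible by $p$. Take an admissible $u$ with non-trivial unipotent reduction at $\fp$. This proves the claim.

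By (\ref{span}), the logarithms of admissible elements span a $\Z_p$-module containing $M_2^2\cL\otimes\Z_p$. Choose a basis $y_1,\dots,y_r$ among them, where $r=3[F:\Q]$, and put $\Psi(t)=\prod_i\exp(t_iy_i)\in L_p$ for $t\in\Z_p^r$. The Jacobian at $0$ of the map $\Psi-\Psi^{-1}:\Z_p^r\to\cL\otimes\Z_p$ has valuation $\kappa\ll\ord_pM_2$. An element $\gamma\in G_p(p^{\kappa+1})$ is determined by $\gamma-\gamma^{-1}$. Hensel's lemma thus gives $L_p\supseteq G_p(p^{2\kappa+1})$, and therefore
$$\prod_{p\mid M_2}[G_p:L_p]\le M^C.$$

Suppose that $p\nmid M_2$, so that $\kappa=0$. Modulo $p$, the map $\Psi-\Psi^{-1}$ is polynomial of degree at most $r$. Its Jacobian is non-zero at $p^r/2$ or more points of $\F_p^r$, and by B\'ezout's theorem at most $r^r$ of these have the same image. So the image of $L_p$ in $\prod_{\fp\mid p}\SL_2(\F_\fp)$ has index at most $2r^r<p$. This product is generated by elements of order $p$, so the index is $1$. Hence $L_p=G_p$, and $L\supseteq G_p$ by Lemma \ref{gour}.

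We may now replace $G$ by $\prod_{p\mid M_2}G_p$. Let $K=\prod_{p\mid M_2}G_p(p)$ and $I=[G:K]\le M^C$. The pronilpotent group $L\cap K$ is the product of its projections $P_p$. As $L_p/P_p$ is a quotient of $L/(L\cap K)$, the index of $P_p$ in $L_p\cap G_p(p)$ is a power of $p$ dividing $I$. Thus $[G:L]\le I^2\prod_{p\mid M_2}[G_p:L_p]\le M^C$. $\Box$

\subsection{Proof of Proposition \ref{est}}

Let $H\subseteq G$ be the closure of the preimage of $\Gamma$ in $\cO^1$. Since $\Gamma$ is a congruence group, strong approximation gives
$$[G:H]=[P\cO^1:\Gamma\cap P\cO^1]\le[\Gamma_\cO:\Gamma]\le42\chi(\Gamma).$$

$(i)$ At most $\log_2[G:H]$ primes have $H_p\ne G_p$. Apply (\ref{borel}) and Lemma \ref{gour}.

$(ii)$ We may assume $\eps=\eps(\Gamma)>0$. For each elliptic or parabolic fixed point $P$, choose a generator $\gamma_P$ of its stabilizer, of least angle in the elliptic case. Let $\rho\ge4$. The set of points moved at most $\rho$ by $\gamma_P$ is a disc or a horodisc. Its quotient by $\langle\gamma_P\rangle$ has area at least $2\sinh(\rho/2)-\pi$. There are at least $\eps\chi(\Gamma)$ orbits of points $P$. By averaging over $\Gamma\backslash\cH$, some point of $\cH$ is moved at most $\rho$ by $\gg\eps e^{\rho/2}$ of the $\gamma_P$.

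Suppose that these elements generate an elementary group. Then either there is only one of them, or they are involutions whose fixed points lie on a geodesic segment of length $\rho$. Translation lengths in $\Gamma$ are $\gg1$, because there are finitely many algebraic integers of bounded degree with bounded conjugates. So there are $O(\rho)$ such involutions. For $\rho=C\log(2+1/\eps)$ the group must therefore be non-elementary, hence Zariski dense.

We use escape from subvarieties \cite[Proposition 3.2]{EMO}: given a proper subvariety of a connected linear group, any generating set of a Zariski dense subgroup has a word outside it, of length bounded in terms of the subvariety. Apply this in $\PSL_2\times\PSL_2$. We get words $\alpha,\beta$ of bounded length such that, with $a=\alpha^2$ and $b=\beta^2$, the $m_0!$-th powers of $a$ and $[a^{60},b^{60}]$ have trace different from $\pm2$. These two elements are then hyperbolic. Squares of elements of $\Gamma_\cO$ lie in $P\cO^1$, so Lemma \ref{index} applies with $M=(2+1/\eps)^C$. Together with (\ref{borel}) it gives
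$$\chi(\Gamma)\le\chi(P\cO^1)[G:H]\ll(2+1/\eps)^C.$$
Since $\eps\le85$ in any case, $(ii)$ follows. $\Box$

\section{Liftings of Frobenius}\label{S3}

Let $p\ge5$ and let $W$ be the ring of Witt vectors of $\overline\F_p$. A {\em $W$-orbifold} $(\cX,m)$ is a smooth proper curve $\cX/W$ with connected fibers, together with finitely many disjoint sections. Each section has a multiplicity $m\ge2$, with $m=\infty$ or $2m+1<p$. We define $\chi$ and $\eps$ as in (\ref{chi}), and require $\chi>0$. For a closed point $x$, let $m(x)$ be the multiplicity of the section through $x$, or $1$ if there is none. A {\em parameter} at $x$ is an element $t$ such that $\widehat\cO_{\cX,x}=W[[t]]$. It is {\em adapted} if it vanishes on the marked section through $x$, when there is one.

Let $R$ be the completed local ring of $\cX$ at the generic point of the special fiber, and let $q$ be a power of $p$. A {\em lifting of degree $q$} is an endomorphism $\ph$ of $R$ which reduces to the $q$-th power map. It extends uniquely to the $p$-adic completion of $W((t))$, where it is given by Taylor's formula, and to finite \'etale extensions of either ring.

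Suppose that two liftings of degree $q$ agree modulo $p^k$. Then $\partial=(\ph_1-\ph_2)/p^k\bmod p$ satisfies $\partial(f)=(df/dt)^q\,\partial(t)$. So $\partial$ is a rational section of the $q$-th power of the tangent bundle of the special fiber, and its order at $x$ is that of $\partial(t)$. In particular,
\begin{equation}\label{neg}
\partial=0\ \text{ if its polar divisor has degree less than }q(2g-2).
\end{equation}

We next describe the local behaviour which we allow. Let $\cE$ be the $p$-adic completion of $W((z))$, and let $\ph$ be a lifting of degree $q$ on $\cE$. Write $\ph(z)=z^q+pa$, and let $\ph_0$ be the lifting with $\ph_0(z)=z^q$. Given $Q\in W[[z]]$, define $u_n,v_n\in W[[z]]$ by
$$u_0=1,\quad v_0=0,\quad u_{n+1}=u_n'+Qv_n,\quad v_{n+1}=u_n+v_n'.$$
Thus $y''=Qy$ implies $y^{(n)}=u_ny+v_ny'$. Put
$$u=\sum_{n\ge0}\ph_0(u_n)\frac{(pa)^n}{n!},\qquad v=\sum_{n\ge0}\ph_0(v_n)\frac{(pa)^n}{n!}.$$
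Since $p^{n-1}/n!\in p\Z_p$ for $n\ge2$, we have
\begin{equation}\label{exp}
v/(pu)=a+pS,
\end{equation}
where $S$ is a convergent series over $\Z_p$ in $a$ and the $\ph_0(Q^{(j)})$.

\begin{definition}
The lifting $\ph$ is {\em ordinary} on $W[[z]]$ if it preserves this ring. It is {\em supersingular} on $W[[z]]$ if, for every choice of the parameter $z$, there are $Q,b\in W[[z]]$ such that $b\bmod p$ has a simple zero at the origin and
\begin{equation}\label{ss}
\frac v{pu}=\frac1b,\qquad Q=(\ph(z)')^2\,\ph(Q)-\frac12\{\ph(z),z\}.
\end{equation}
\end{definition}

Here $\{\ ,\ \}$ is the Schwarzian derivative. The first equation gives $a\equiv1/b\bmod p$. So $\ph(z)'/p$ has a double pole modulo $p$. It is thus a unit of $\cE$, and the Schwarzian lies in $\cE$.

\begin{definition}
A lifting $\ph$ of degree $q$ on $(\cX,m)$ is {\em canonical} if the following hold, where $t$ denotes an adapted parameter at $x$.
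\begin{enumerate}
\item[(a)] If $m(x)<\infty$, then $\ph$ is ordinary or supersingular on $W[[t^{1/m(x)}]]$. We call $x$ ordinary or supersingular accordingly.
\item[(b)] If $m(x)=\infty$, then $\ph(t)\in t^qW[[t]]^\times$.
\item[(c)] The sum of $1/m(x)$ over the supersingular points is $(q-1)\chi/2$.
\end{enumerate}
\end{definition}

A {\em covering} of $W$-orbifolds is a finite map which, in suitable adapted parameters, is everywhere of the form $t=z^e$ with $p\nmid e$, the multiplicity below being $e$ times the multiplicity above. It is clear from the definition that a lifting on the base is canonical if and only if its extension to the cover is canonical.

\begin{theorem}\label{rig}
Let $(\cX,m_1)$ and $(\cX,m_2)$ be $W$-orbifolds with the same underlying curve, admitting canonical liftings $\ph_1,\ph_2$ of degrees $q_1\le q_2$. If $\eps_1,\eps_2<1/q_2$, then $\ph_1=\ph_2$, and the two orbifolds have the same sections with the same multiplicities.
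\end{theorem}

We first show that a canonical lifting has few poles, and that it remembers the multiplicities on the special fiber.

\begin{lemma}\label{first}
Let $\ph$ be a canonical lifting of degree $q$ on $(\cX,m)$.
\begin{enumerate}
\item[(i)] If $x$ is not supersingular, $\ph$ preserves $\widehat\cO_{\cX,x}$. If moreover $m(x)>1$ and $t$ is adapted, then $\ph(t)\in tW[[t]]$.
\item[(ii)] For any parameter $t$ at $x$, the function $(\ph(t)-t^q)/p\bmod p$ has a simple pole if $x$ is supersingular with $m(x)=1$, and is regular otherwise.
\item[(iii)] We have $d\ph\not\equiv0\bmod p^2$. The reduction of $\ph$ modulo $p^2$ determines the supersingular points and all the values $m(x)$.
\end{enumerate}
\end{lemma}

{\bf Proof.} Parts $(i)$ and $(ii)$ are clear if $m(x)=\infty$. Otherwise put $m=m(x)$, take $t$ adapted and let $z=t^{1/m}$.

$(i)$ The element $\ph(z)/z^q$ is the $m$-th root of $\ph(t)/t^q$ congruent to $1$, so it is a series in $t$. Hence all exponents in $\ph(z)\in W[[z]]$ are congruent to $q$ modulo $m$. If $m>1$ there is no constant term. Now use $\ph(t)=\ph(z)^m$.

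$(ii)$ The order of the pole does not depend on $t$, because two liftings which preserve $W[[t]]$ differ by a regular $\partial$. At a supersingular point the function is $mz^{q(m-1)}/b$, and the claim follows.

$(iii)$ Put $\theta_t=p^{-1}d\ph(t)/dt\bmod p$. By the chain rule, $\theta=\theta_t\,dt^{\otimes(1-q)}$ is a rational section of $\Omega^{\otimes(1-q)}$ on the special fiber, and $\theta_t=z^{(q-1)(m-1)}\theta_z$. The order of $\theta_z$ is $-2$ at a supersingular point. Such points exist by (c), so $\theta\ne0$. We obtain
$$q-1-\ord_x\theta\ \le\ \begin{cases}(q-1)/m(x)&\text{if $x$ is ordinary,}\\(q+1)/m(x)&\text{if $x$ is supersingular,}\\0&\text{if }m(x)=\infty.\end{cases}$$
By (c), the resulting lower bounds for $\ord_x\theta$ add up to
$$(q-1)(\chi-(2g-2))-(q-1)\chi=(1-q)(2g-2),$$
which is the degree of $\theta$. So equality holds at every point. If $m(x)$ is finite, the integer $q-1-\ord_x\theta$ exceeds $2$, because $2m(x)+1<p$. It therefore divides only one of $q-1$ and $q+1$, and it determines both $m(x)$ and the type of $x$. $\Box$

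The poles of a supersingular lifting modulo $p^k$ grow with $k$. The next lemma shows that the first difference between two such liftings nevertheless has a bounded pole.

\begin{lemma}\label{double}
Let $\ph_1,\ph_2$ be liftings of degree $q$, both supersingular on $W[[z]]$, which agree modulo $p^k$ for some $k\ge1$. Then $(\ph_1(z)-\ph_2(z))/p^k\bmod p$ has at most a double pole.
\end{lemma}

{\bf Proof.} Let $a_i,b_i,Q_i$ be attached to $\ph_i$. We have $a_1\equiv a_2\bmod p^{k-1}$. So the units $\ph_i(z)'/p$ agree modulo $p^{k-1}$, and so do the two Schwarzians. The second equation in (\ref{ss}) gives
$$Q_1-Q_2\equiv(\ph_1(z)')^2\,\ph_1(Q_1-Q_2)\pmod{p^{k-1}}.$$
As $p$ divides $\ph_1(z)'$, this forces $Q_1\equiv Q_2\bmod p^{k-1}$. By (\ref{exp}) and the first equation in (\ref{ss}),
$$a_1-a_2\equiv\frac1{b_1}-\frac1{b_2}=\frac{b_2-b_1}{b_1b_2}\pmod{p^k}.$$
Thus $b_2-b_1$ lies in $W[[z]]\cap p^{k-1}\cE=p^{k-1}W[[z]]$. Divide by $p^{k-1}$. $\Box$

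\subsection{Proof of Theorem \ref{rig}}

The hypothesis says that
\begin{equation}\label{ineq}
(q_2-1)\chi_i<q_2(2g-2)\qquad(i=1,2).
\end{equation}

{\em Step 1: the liftings agree modulo $p^2$.} Put $r=q_2/q_1$. Let $\psi$ be any lifting of degree $r$, with $\psi$ the identity if $r=1$. If $\ph_i(t)=t^{q_i}+pa_i$, then $\psi(\ph_1(t))\equiv t^{q_2}+pa_1^r\bmod p^2$. So $\partial=(\ph_2-\psi\ph_1)/p\bmod p$ has $\partial(t)=a_2-a_1^r$. By Lemma \ref{first} $(ii)$ and (c), its polar divisor has degree at most
$$\tfrac12(q_2-1)\chi_2+\tfrac12r(q_1-1)\chi_1<q_2(2g-2).$$
Hence $\partial=0$ by (\ref{neg}). If $r>1$, this gives $d\ph_2\equiv0\bmod p^2$, contrary to Lemma \ref{first} $(iii)$. So $q_1=q_2=q$ and $\ph_1\equiv\ph_2\bmod p^2$. By the same lemma, the two orbifolds have the same supersingular points and the same multiplicities $m(x)$ on the special fiber. In particular $\chi_1=\chi_2=\chi$.

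At a point with $m(x)>1$ the two marked sections might still differ. Choose adapted parameters $t_1$ and $t_2=t_1-s$ for them, where $s=s_x\in pW$. We must show that $s=0$. Let $\tilde s$ be the image of $s$ under $\ph_1$ or $\ph_2$; it has the same valuation as $s$.

{\em Step 2: the liftings agree.} Suppose that $\ph_1\equiv\ph_2\bmod p^k$ with $k\ge2$, and put $\partial=(\ph_1-\ph_2)/p^k\bmod p$. By Lemma \ref{first} $(i)$, $\partial$ is regular outside the supersingular points. By Lemma \ref{double} it has at most double poles at the supersingular points with $m(x)=1$.

Let $x$ be supersingular with $m=m(x)>1$. We claim that $p^k\mid s$ and that $\partial$ is regular at $x$. Put $j=\ord_ps\ge1$, $z_1=t_1^{1/m}$ and $z_2=z_1(1-s/t_1)^{1/m}$. The $p$-adic completions of $W((z_1))$ and $W((z_2))$ are the same ring. Let $\gamma$ be its automorphism $f(z_1)\mapsto f(z_2)$, which is the identity modulo $p^j$. Then $\ph_3=\gamma^{-1}\ph_2\gamma$ is supersingular on $W[[z_1]]$, and it agrees with $\ph_1$ modulo $p^l$, where $l=\min(j,k)$. Put $\partial'=(\ph_1-\ph_3)/p^l\bmod p$. By Lemma \ref{double},
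$$\partial'(t_1)=mz_1^{q(m-1)}\partial'(z_1)$$
vanishes at $x$. On the other hand, $\gamma$ fixes $\ph_2(t_1)$ modulo $p^{j+1}$, because this element is $t_1^q$ plus a multiple of $p$. Hence
$$\ph_3(t_1)=\gamma^{-1}(\ph_2(t_1))-\tilde s\equiv\ph_2(t_1)-\tilde s\pmod{p^{j+1}}.$$
If $j<k$, then $\partial'(t_1)$ is the non-zero constant $\tilde s/p^j$, a contradiction. So $j\ge k$, and $\partial(t_1)=\partial'(t_1)-\tilde s/p^k$ is regular. This proves the claim.

The polar divisor of $\partial$ thus has degree at most $(q-1)\chi$. By (\ref{ineq}) and (\ref{neg}), $\partial=0$. Induction on $k$ gives $\ph_1=\ph_2$, and the claim gives $s_x=0$ at all supersingular points with $m(x)>1$.

{\em Step 3: the remaining sections.} Suppose that $m(x)>1$ and that $x$ is not supersingular. By Lemma \ref{first} $(i)$, the common lifting satisfies $\ph(t_1)=t_1^q+pt_1f(t_1)$ with $f\in W[[t_1]]$, and $\ph(t_2)=\ph(t_1)-\tilde s$ vanishes at $t_1=s$. Hence $\tilde s=s^q+psf(s)$. Comparing valuations gives $s=0$. $\Box$

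\section{Reduction of Shimura curves and of their coverings}\label{S4}

Fix an isomorphism of $\C$ with an algebraic closure of $W[1/p]$, so that we can speak of models over $W$ of complex curves. We use three standard facts.

\begin{itemize}
\item The scheme of isomorphisms between two stable pointed curves is finite and unramified \cite{DM,Kn}. So a complex isomorphism between two such curves over $W$ is defined over $W$, and an automorphism which is trivial on the special fiber is trivial.
\item Let $\cX/W$ be a smooth proper curve. Every Galois \'etale cover of $\cX_\C$ of degree prime to $p$ extends to a finite \'etale cover of $\cX$. If $A$ is the ring of integers of a finite extension of $W[1/p]$, every finite \'etale cover of $\cX_A$ comes from one of $\cX$ \cite[Exp.\,X]{SGA}.
\item Let $X\to Y$ be a finite map of curves of genus at least $2$ over the fraction field of $A$. If $X$ has a smooth proper model, so does $Y$, and the map extends to a finite map of these models \cite[Corollary 4.10]{LL}.
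\end{itemize}

\begin{lemma}\label{quot}
Let $\cX/W$ be a smooth proper curve of genus at least $2$. Let $J\subseteq\Aut(\cX_\C)$ be a subgroup whose stabilizers on $\cX(\C)$ have order prime to $p$. Then $\cX/J$ is smooth, the branch points extend to disjoint sections, and $\cX\to\cX/J$ is everywhere of the form $t=z^e$ with $p\nmid e$.
\end{lemma}

{\bf Proof.} Suppose that $\gamma\ne1$ fixes a closed point with parameter $z$. Then $\gamma(z)-z$ is a non-unit of $W[[z]]$ which is not divisible by $p$. By Weierstrass preparation it has a zero in characteristic $0$, so $\gamma$ has order prime to $p$. The stabilizer of the closed point therefore has order prime to $p$. By averaging we find a parameter on which it acts through a faithful character. $\Box$

\begin{proposition}\label{can}
Let $\Gamma$ be a congruence group of degree at most $d$, and let $p$ be good for $\Gamma$. Then $(X_\Gamma,m_\Gamma)$ extends to a $W$-orbifold with a canonical lifting of degree $q\le p^d$.
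\end{proposition}

{\bf Proof.} The split real place embeds $F$ in $\C$, and so determines a prime $\fp\mid p$. Let $q=\Nm\fp$. Choose a torsion-free normal subgroup $\Gamma'\subseteq\Gamma$, defined by a principal congruence condition in $\cO$ whose level is prime to $\fp$ and sufficiently divisible. When $F\ne\Q$ we impose the condition on $\cO^\times$; the image lies in $\Gamma$ by Chevalley's theorem on congruence subgroups of $\cO_F^\times$. If there are cusps, then $\eps(\Gamma')\le6/N$ at level $N$. So in all cases we may assume $\eps(\Gamma')<1/q$.

The curve $X_{\Gamma'}$ has a smooth proper model $\cX'/W$ on which the cusps are disjoint sections. Away from the cusps it carries a $p$-divisible $\cO_{F,\fp}$-module of dimension $1$ and relative height $2$, which is a universal deformation at each closed point. For $F=\Q$ see \cite{DR,Bu}. For $F\ne\Q$ see \cite[4.5.4 and \S\S5--6]{Ca}.

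Let $(E,\nabla)$ be the rank two summand of the Dieudonn\'e crystal which contains the Hodge line $\Fil$. By Grothendieck--Messing theory \cite{Me}, the Kodaira--Spencer map $\Fil\to(E/\Fil)\otimes\Omega$ is an isomorphism. For each local lifting $\ph$ of degree $q$, the $q$-power Frobenius gives a horizontal map $\Phi_\ph:\ph^*E\to E$. Since the other summands have zero Hodge filtration, $\Phi_\ph$ induces an isomorphism $\ph^*(E+p^{-1}\Fil)\simeq E$. In particular $p^{-1}\det\Phi$ makes $\det E$ a unit-root crystal.

Let $z$ be any parameter at a closed point which is not a cusp. Over $W[[z]]$ the crystal $\det E$ has a horizontal generator. Units have square roots, so we can choose a generator $e$ of $\Fil$ such that $e\wedge e'$ is horizontal, where $e'=\nabla_{d/dz}e$. Then $e,e'$ is a basis and $e''=Qe$ with $Q\in W[[z]]$. With $\ph_0(z)=z^q$, write
$$\Phi_{\ph_0}(\ph_0^*e)=p(\alpha e+\beta e'),\qquad\Phi_{\ph_0}(\ph_0^*e')=\xi e+\eta e',\qquad\alpha\eta-\beta\xi\in W[[z]]^\times.$$
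The second vector is horizontal modulo $p$, so $\eta'\equiv-\xi$. Hence the Hasse invariant $\eta\bmod p$ has only simple zeros. It is a section of $(E/\Fil)^{\otimes(1-q)}$. If there are no cusps, $\deg\det E=0$, and the Kodaira--Spencer isomorphism shows that there are $(q-1)\chi(\Gamma')/2$ zeros. For modular curves this is the classical count of supersingular points.

By Taylor's formula for a crystal, in the notation of Section \ref{S3},
$$\Phi_\ph(\ph^*e)=u\,\Phi_{\ph_0}(\ph_0^*e)+v\,\Phi_{\ph_0}(\ph_0^*e').$$
So $\Phi_\ph$ preserves $\Fil$ if and only if $v/(pu)=-\beta/\eta$. By (\ref{exp}) this equation has a unique solution $a\in\cE$. The same argument over $R$, with any generator of $\Fil$, gives a unique lifting $\ph$ on $\cX'$ for which $\Phi_\ph$ preserves $\Fil$.

Where $\eta$ is a unit, $\ph$ is ordinary. Where it is not, $\beta$ is a unit, and the first equation of (\ref{ss}) holds with $b=-\eta/\beta$. For the second, put $\zeta=\ph(z)$ and $\Phi_\ph(\ph^*e)=\lambda e$. Horizontality gives
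$$(\lambda e)''=(\zeta''/\zeta')(\lambda e)'+\zeta'^2\ph(Q)\lambda e.$$
The coefficients of $e'$ give $2\lambda'/\lambda=\zeta''/\zeta'$, and those of $e$ then give the required equation. At a cusp the universal curve is a Tate curve over $W((t))$, and $t\mapsto t^p$ preserves $\Fil$ \cite[Appendix 2]{Ka}. Hence $\ph(t)=t^p$ there. So $\ph$ is canonical.

The group $\Gamma/\Gamma'$ acts on $\cX'$ and preserves the cusps. By Theorem \ref{rig} it commutes with $\ph$. Its stabilizers have order at most $m_0$ or, at the cusps, order dividing the level. By Lemma \ref{quot}, $\cX'\to\cX'/(\Gamma/\Gamma')$ is a covering of $W$-orbifolds, and $\ph$ descends to a canonical lifting on the quotient. $\Box$

In the next lemma the covering need not be Galois, and $p$ may divide the order of its monodromy group.

\begin{lemma}\label{good}
Let $p\ge5$. Let $\Delta$ be a surface group such that $\Delta\backslash\cH$ has a smooth proper model $\cX/W$. Let $\Delta'$ be a Fuchsian group containing $\Delta$ with index $n$ prime to $p$. Then $\Delta$ has a subgroup $\Delta_0$, normal and of finite index in $\Delta'$, such that $\Delta_0\backslash\cH$ extends to a finite \'etale cover $\cZ\to\cX$.
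\end{lemma}

{\bf Proof.} Let $x_1,\dots,x_r$ be the elliptic generators in a standard presentation of $\Delta'$. Their orders $n_i$ divide $n$, since $\Delta$ is torsion-free. For each $i$ we construct a homomorphism from $\Delta'$ to a finite group of order prime to $p$ which is injective on $\langle x_i\rangle$. Generators which are not mentioned are sent to $1$.

If $\Delta'$ has positive genus, send one pair of hyperbolic generators to the standard generators of the dihedral group of order $4n_i$, and send $x_i$ to the inverse of their commutator. If the genus is $0$, then $r\ge3$. Choose a prime $\ell$ with $\ell\equiv1\bmod2n$ and $\ell\equiv2\bmod p$, so that $p\nmid|\PSL_2(\F_\ell)|$. Send three of the generators, including $x_i$, to
$$\sigma=\begin{pmatrix}\alpha&1\\0&\alpha^{-1}\end{pmatrix},\qquad\tau=\begin{pmatrix}\beta&0\\ \nu&\beta^{-1}\end{pmatrix},\qquad(\sigma\tau)^{-1}.$$
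Here $\alpha,\beta\in\F_\ell^\times$ give $\sigma$ and $\tau$ the required orders, and $\nu$ is used to prescribe the trace, and so the order, of $\sigma\tau$.

The intersection of the kernels is a torsion-free normal subgroup $\Lambda\subseteq\Delta'$ of index prime to $p$. Put $Y_1=\Lambda\backslash\cH$ and $X_1=(\Delta\cap\Lambda)\backslash\cH$. The curve $X_1$ is a Galois cover of $\Delta\backslash\cH$ of degree prime to $p$, so it extends to an \'etale cover $\cX_1\to\cX$. Over a suitable ring $A$, the map $X_1\to Y_1$ then extends to a finite map $\cX_{1,A}\to\cY_1$ of smooth models. Its degree divides $[\Delta':\Delta\cap\Lambda]$, which is prime to $p$. So it is separable on the special fiber, and it is \'etale by the Riemann--Hurwitz formula.

The group $\Delta'/\Lambda$ acts on $\cY_1$. Let $\Delta_0$ be the intersection of the $\Delta'$-conjugates of $\Delta\cap\Lambda$. Then $\Delta_0\backslash\cH$ is a component of the fiber product over $Y_1$ of the translates of $X_1\to Y_1$. It therefore has a model which is \'etale over $\cX_{1,A}$, and so over $\cX_A$. This cover descends to $W$. $\Box$

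Let $\mu_\Gamma$ be the pullback of $m_\Gamma$ under $\cH\to\Delta_\Gamma\backslash\cH=X_\Gamma$.

\begin{proposition}\label{key}
Let $\Gamma$ have degree at most $d$, and let $p$ be good for $\Gamma$ with $p^d\eps(\Gamma)<1$. Let $\Delta\subseteq\Delta_\Gamma$ be a normal subgroup of index prime to $p$. Then every Fuchsian group $\Delta'$ which contains $\Delta$ with index prime to $p$ preserves $\mu_\Gamma$.
\end{proposition}

{\bf Proof.} The curve $\Delta\backslash\cH$ extends to an \'etale cover of the model of Proposition \ref{can}. Let $\cZ$ be the further cover given by Lemma \ref{good}. By pullback it is a $W$-orbifold with $\eps=\eps(\Gamma)$ and with a canonical lifting of degree at most $p^d$. An element of $\Delta'/\Delta_0$ acts on $\cZ$ and carries this structure to another one of the same kind. By Theorem \ref{rig} the two coincide. $\Box$

\subsection{Proof of Theorem \ref{A}}\label{pA}

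We may assume that $\chi=\chi(\Gamma)$ is large in terms of $d$. By Proposition \ref{est} $(ii)$ we then have $g\ge2$, and $p^d\eps(\Gamma)<1$ for every $p\le(\log\chi)^2$. A Fuchsian group containing $\Delta_\Gamma$ does so with index at most $42\chi$, and this index has $O(\log\chi)$ prime factors. By Proposition \ref{est} $(i)$ we can find a good prime $p\le(\log\chi)^2$ outside any given set of $O(\log\chi)$ primes.

$(i)$ Suppose that $\Delta_\Gamma$ is arithmetic. Then $\Delta_\Gamma\subseteq\Delta'=\Gamma_{\cO'}$ for an Eichler order $\cO'$ of square-free level over a totally real field $F'$. The bound of Chinburg and Friedman gives $[F':\Q]\ll\log\chi$ (cf.\,\cite[\S3]{BGLS}). Choose $p$ as above, with $p\nmid[\Delta':\Delta_\Gamma]$ and $p>2[F':\Q]+1$. Then $[F'(\zeta_p):F']>2$. By Chebotarev's theorem there is a prime $\fl$ of $F'$, dividing neither $p$ nor the discriminant of $\cO'$, with $\Nm\fl\not\equiv\pm1\bmod p$. So $\PGL_2(\F_\fl)$ has order prime to $p$.

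The group $\Delta'$ fixes the vertex $\cO'_\fl$ of the Bruhat--Tits tree at $\fl$. Let $\cO''$ be the order which agrees with $\cO'$ away from $\fl$ and is an adjacent vertex at $\fl$, and put $\Delta''=\Gamma_{\cO''}$. By strong approximation, each of $\Delta'$ and $\Delta''$ is transitive on the neighbours of its vertex. Hence $\Delta'\cap\Delta''$ has index $\Nm\fl+1$ in both.

Let $\Delta$ be the kernel of $\Delta_\Gamma\to\PGL_2(\F_\fl)$. It lies in $\Delta'\cap\Delta''$, and $[\Delta'':\Delta]=[\Delta':\Delta]$ is prime to $p$. By Proposition \ref{key}, both $\Delta'$ and $\Delta''$ preserve the infinite discrete set $\{\mu_\Gamma>1\}\subset\cH$. So they generate a discrete group, in which $\Delta'$ has finite index. This group must have a finite orbit on the vertices of the tree. But it is transitive on the edges, a contradiction.

$(ii)$ By $(i)$ and Margulis' theorem, $\Delta^+=\Comm(\Delta_\Gamma)$ is a lattice. Choose $p$ as above with $p\nmid[\Delta^+:\Delta_\Gamma]$. By Proposition \ref{key}, $\mu_\Gamma$ descends to $Y=\Delta^+\backslash\cH$. The map $X_\Gamma\to Y$ has ramification index $m_{\Delta^+}(y)$ at every point above $y$. So it is an orbifold covering
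$$(X_\Gamma,m_\Gamma)\longrightarrow(Y,\,m_{\Delta^+}\cdot\mu_\Gamma).$$
The target is therefore uniformized by a lattice $\Gamma^+\supseteq\Gamma$. As it contains $\Gamma$, this is a congruence group of the same degree. $\Box$

\subsection{Proof of Theorem \ref{B}}\label{pB}

Put $\chi_i=\chi(\Gamma_i)$, and assume that $\chi_1\le\chi_2$ and that $\chi_1$ is large. Given an \'etale correspondence $Z$, use the universal cover of $Z$ to uniformize both curves. The surface groups $\Delta_1$ and $\Delta_2$ are then commensurable, and we have to prove that $\mu_{\Gamma_1}=\mu_{\Gamma_2}$.

If $\eps(\Gamma_i)=0$ for one $i$, both surface groups are arithmetic. By Theorem \ref{A} $(i)$, both functions are then identically $1$.

Otherwise $\Delta_1$ and $\Delta_2$ have the same commensurator $\Delta^+$, which is a lattice. Theorem \ref{A} $(ii)$ gives congruence groups $\Gamma_1^+$ and $\Gamma_2^+$ with the same underlying curve $Y=\Delta^+\backslash\cH$. We have
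$$\chi(\Gamma_2^+)=\frac{\chi(\Delta^+)}{1-\eps(\Gamma_2)}\le2\chi_1,\qquad\eps(\Gamma_1),\ \eps(\Gamma_2)\ll\chi_1^{-c}.$$
So there is a prime $p\le(\log\chi_1)^2$ which is good for $\Gamma_1$ and for $\Gamma_2^+$ and does not divide $[\Delta^+:\Delta_1]$. It satisfies $p^d\eps(\Gamma_i)<1$ for $i=1,2$.

Apply Lemma \ref{good} to $\Delta_1\subseteq\Delta^+$. The resulting curve $\cZ$ is \'etale over the model of $X_{\Gamma_1}$. So $\mu_{\Gamma_1}$ makes it a $W$-orbifold with a canonical lifting and with $\eps=\eps(\Gamma_1)$.

By Lemma \ref{quot}, the quotient of $\cZ$ by $\Delta^+/\Delta_0$ is a smooth model of $Y$ on which the elliptic points of $\Delta^+$ extend to disjoint sections. The model given by Proposition \ref{can} for $\Gamma_2^+$ has the same property, since $m_{\Gamma_2^+}=m_{\Delta^+}\cdot\mu_{\Gamma_2}$. The curve $Y$ marked at these points is stable, so the two models coincide. It follows that $\mu_{\Gamma_2}$ makes $\cZ$ a $W$-orbifold which covers that of $\Gamma_2^+$. This second structure has a canonical lifting too, and it has $\eps=\eps(\Gamma_2)$. Theorem \ref{rig} gives $\mu_{\Gamma_1}=\mu_{\Gamma_2}$. $\Box$

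\subsection{The curves $X_0(D,N)$ and other examples}\label{ex}

{\bf Proof of Corollary \ref{X0}.} Write $X=X_\Gamma$, and let $\cO$ be the Eichler order of discriminant $D$ and level $N$. The group $\Gamma_\cO$ is a maximal lattice \cite{Bo}, and $\Gamma_\cO/\Gamma=W_0(D,N)/U$. By (\ref{borel}), $\chi(\Gamma)\to\infty$ with $DN$, so Theorem \ref{A} applies. Automorphisms of $X$ lift to the normalizer of $\Delta$. Hence $X\to X_{\Gamma^+}$ is invariant under $\Gamma_\cO/\Gamma$. This gives $\Gamma^+\supseteq\Gamma_\cO$, and equality holds by maximality. So $[\Comm(\Delta):\Delta]=|W_0(D,N)/U|$, and $\Comm(\Delta)$ consists of the lifts of the Atkin--Lehner involutions and the identity.

If two such curves have a common \'etale cover, Theorem \ref{B} shows that the two groups $\Gamma^+$ uniformize the same orbifold, so they are conjugate. The commensurability class of $\Gamma_\cO$ determines $D$. The primes dividing $N$ are those $p\nmid D$ for which $\Gamma_\cO$ fixes no vertex of the tree at $p$. $\Box$

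\vspace{0.2cm}
{\bf Examples.} Exceptions to Theorem \ref{A} $(i)$ do occur. The Klein quartic $X(7)$ has an arithmetic surface group, and is in fact a Shimura curve over $\Q(\cos(2\pi/7))$ \cite{El2}. By Theorem \ref{A}, only finitely many modular curves have an arithmetic surface group.

The group $\Gamma^+$ can be much larger than the normalizer of $\Gamma$. Let $\ell\equiv1\bmod12$ be prime, and let $X_\Gamma$ be the non-split Cartan curve of level $\ell$. It has no elliptic points and all its cusps have width $\ell$. So $\Delta_\Gamma$ is a non-normal subgroup of index $\ell(\ell-1)$ in the triangle group $(2,3,\ell)$, and $\Gamma^+=\PSL_2(\Z)$ for large $\ell$. This curve has many hidden symmetries, and all of them are modular.

\end{document}
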